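\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}\usepackage[T1]{fontenc}\usepackage{lmodern}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb C}\newcommand{\IN}{\mathbb N}\newcommand{\IR}{\mathbb R}
\newcommand{\IT}{\mathbb T}\newcommand{\IZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}\newcommand{\CD}{\mathcal D}\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}\newcommand{\CR}{\mathcal R}\newcommand{\CZ}{\mathcal Z}
\newcommand{\FA}{\mathfrak A}\newcommand{\FD}{\mathfrak D}\newcommand{\FL}{\mathfrak L}
\renewcommand{\phi}{\varphi}\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}\newcommand{\ad}{\operatorname{Ad}}
\newcommand{\ev}{\operatorname{ev}}\newcommand{\eins}{\mathbf 1}
\newcommand{\cstar}{\texorpdfstring{\ensuremath{\mathrm C^*}}{C*}}
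\newcommand{\cc}{\simeq_{\mathrm{cc}}}
\newcommand{\hN}{\hat N}\newcommand{\KKt}{KK^{\Gamma,\hat N}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{theoremi}{Theorem}\renewcommand{\thetheoremi}{\Alph{theoremi}}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{rem}[theorem]{Remark}

\title[Amenable group actions beyond strong outerness]{Actions of amenable groups on finite $\CZ$-stable \cstar-algebras beyond strong outerness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to cocycle conjugacy, arbitrary actions of countable amenable groups on unital, separable, simple, nuclear, $\CZ$-stable \cstar-algebras with a trace.
The invariant consists of equivariant Kasparov theory, taken relative to the inner part of the action, and the induced action on the uniform tracial completion.
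Neither an outerness condition nor the UCT is assumed, and amenable outer actions of all countable groups are covered as well.
For a torsion-free amenable group $\Gamma$ and a finite strongly self-absorbing \cstar-algebra $\CD$ we obtain the following.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Two outer $\Gamma$-actions on $\CD$ are cocycle conjugate if and only if their extensions to the hyperfinite II$_1$-factor $\CR$ are.
\item Every $\Gamma$-action on $\CR$ is cocycle conjugate to such an extension.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

By the work of Connes, Jones and Ocneanu \cite{Con75,Jon80,Ocn85}, an action of a countable amenable group $\Gamma$ on the hyperfinite II$_1$-factor $\CR$ is determined up to cocycle conjugacy by two data: the normal subgroup that acts by inner automorphisms, and the characteristic invariant.
In particular there is only one outer action.
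The theory for finite \cstar-algebras has concentrated on counterparts of this last statement, and hence on \emph{strongly outer} actions, which remain outer in tracial weak closures.
Following results such as \cite{Kis95,Sat10,MS12}, Szab\'o conjectured that a torsion-free amenable group has exactly one strongly outer action on each strongly self-absorbing \cstar-algebra $\CD$.
In \cite{Sza19} he proved this for the groups obtained from the trivial group by directed unions and extensions by $\IZ$.
The conjecture has since been settled, by Gabe--Szab\'o \cite{GS24} for infinite $\CD$ and very recently by Gardella \cite{Gar26} for finite $\CD$.
Gardella in fact classifies the strongly outer amenable actions of groups with the Haagerup property on unital, finite, classifiable \cstar-algebras.

Much less is known without strong outerness.
The closest result we are aware of is due to Nawata \cite{Naw26}.
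He shows that Connes' invariants classify the aperiodic automorphisms of the Razak--Jacelon algebra, as well as those aperiodic automorphisms of a UHF algebra of infinite type that tensorially absorb the identity map of that algebra.
Our first result says that the whole Connes--Jones--Ocneanu classification is visible on $\CD$.
Here an action is called \emph{outer} if every $g\neq1$ acts by an outer automorphism of the \cstar-algebra itself, and $\bar\alpha$ denotes the extension of $\alpha$ to the weak closure.

\begin{theoremi}\label{thmA}
Let $\Gamma$ be a countable torsion-free amenable group and $\CD$ a finite strongly self-absorbing \cstar-algebra.
Then $\alpha\mapsto\bar\alpha$ induces a bijection from the cocycle conjugacy classes of outer $\Gamma$-actions on $\CD$ onto the cocycle conjugacy classes of all $\Gamma$-actions on $\CR$.
\end{theoremi}

For finite $\CD$, the uniqueness theorems of \cite{Sza19,Gar26} describe the fibre of this map over one point, namely the outer action on $\CR$.
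For $\Gamma=\IZ$, Theorem \ref{thmA} removes the absorption hypothesis from Nawata's theorem on UHF algebras, and it classifies the aperiodic automorphisms of the Jiang--Su algebra $\CZ$.

Injectivity in Theorem \ref{thmA} comes from a general classification theorem.
Let $\FA$ be the class of unital, separable, simple, nuclear, $\CZ$-stable \cstar-algebras with at least one tracial state.
For $A\in\FA$ let $j_A:A\to\bar A$ be the inclusion into the uniform tracial completion \cite{Oza13}; if $A$ is monotracial, then $\bar A\cong\CR$.
The unitaries that implement the inner part $N\subseteq\Gamma$ of an action $\alpha$ on $A$ form a $\Gamma$-equivariant central extension $\hN(\alpha)$ of $N$ by $\IT$, which we call the \emph{twist} of $\alpha$.
We write $\KKt$ for the version of Kasparov's $KK^\Gamma$ built from modules that respect a twist $\hN$.

\begin{theoremi}\label{thmB}
Let $\Gamma$ be a countable group, and let $\alpha:\Gamma\curvearrowright A$ and $\beta:\Gamma\curvearrowright B$ be actions on $A,B\in\FA$.
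Suppose that both actions are amenable modulo inner automorphisms (Definition \ref{def:adm}).
This is automatic if $\Gamma$ is amenable, and it holds for all amenable outer actions.
Then $\alpha$ and $\beta$ are cocycle conjugate if and only if there are
\begin{enumerate}
\item an identification $\hN$ of the twists $\hN(\alpha)$ and $\hN(\beta)$,
\item an invertible $x\in\KKt(A,B)$ with $x_*[\eins_A]=[\eins_B]$ in $K_0(B)$, and
\item a cocycle conjugacy $\theta:(\bar A,\bar\alpha)\to(\bar B,\bar\beta)$ that respects $\hN$,
\end{enumerate}
such that $x\otimes[j_B]=[\theta\circ j_A]$ in $\KKt(A,\bar B)$.
\end{theoremi}

For outer actions the twist can be ignored, and $\KKt=KK^\Gamma$.
For strongly outer actions of groups with the Haagerup property, Theorem \ref{thmB} is essentially due to Gardella \cite{Gar26}, who introduced a compatibility condition of this form.
He also shows that in this case $\theta$ can be replaced by an equivariant affine homeomorphism of the trace spaces, given the UCT.
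In the monotracial case the invariant takes the following concrete form.
We write $\hat\tau_A$ for the trace on $A\rtimes\Gamma$ obtained from the trace of $A$ and the canonical conditional expectation.

\begin{theoremi}\label{thmC}
Let $\Gamma$ be a countable torsion-free amenable group, and let $A,B\in\FA$ be monotracial and satisfy the UCT.
Two outer actions $\alpha:\Gamma\curvearrowright A$ and $\beta:\Gamma\curvearrowright B$ are cocycle conjugate if and only if
\begin{enumerate}
\item $\bar\alpha$ and $\bar\beta$ have the same inner part and characteristic invariant, and
\item there is an invertible $x\in KK^\Gamma(A,B)$ such that $x_*[\eins_A]=[\eins_B]$ and $\hat\tau_B\circ(x\rtimes\Gamma)_*=\hat\tau_A$ on $K_0(A\rtimes\Gamma)$.
\end{enumerate}
\end{theoremi}

Our strategy is to classify lifts along the trace-kernel extension and then to descend from the sequence algebra by reindexing.
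This strategy goes back to Schafhauser \cite{Sch20,Sch24} and Carri\'on--Gabe--Schafhauser--Tikuisis--White \cite{CGSTW}, and it is also the one followed in \cite{Gar26}.
There, the required absorption is obtained by tensoring with Bernoulli shifts, which erases the information we want to keep.
We use instead that Kishimoto's lemma \cite{Kis81} gives elements with orthogonal translates \emph{inside the trace-kernel ideal}.
This idea is familiar from work on equivariant property (SI) \cite{Sza21si,Naw26}.
Combined with an averaging argument in the spirit of \cite{GS24}, it lets us embed any auxiliary representation into that ideal, orthogonally to a given separable subalgebra.
The summands by which Kasparov theory forces one to stabilize can then be removed by hand.
We therefore need neither equivariant $\CZ$-stability nor the $KK$-uniqueness theorem of \cite{Sza26}.
Moreover, our intertwining argument never needs to know that a given embedding $A\to B$ is a $KK^\Gamma$-equivalence, and Theorem \ref{thmB} makes no use of the Baum--Connes machinery.

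Theorem \ref{thmB} takes the action on $\bar A$ as part of the invariant.
We do not classify these actions when $A$ has more than one trace, and we do not treat non-unital or purely infinite algebras.

Section \ref{sec:1} fixes terminology, and Section \ref{sec:2} contains what we need from Kasparov theory.
Lifts are classified in Section \ref{sec:3}.
Theorems \ref{thmB} and \ref{thmC} are proved in Section \ref{sec:4}, and Theorem \ref{thmA} in Section \ref{sec:5}.
A reader who is interested only in outer actions, which suffice for Theorems \ref{thmA} and \ref{thmC}, may take $N=\{1\}$ in Sections \ref{sec:1}--\ref{sec:4}.

\section{Preliminaries}\label{sec:1}

Throughout, $\Gamma$ is a countable discrete group.
We use that algebras in $\FA$ have stable rank one and strict comparison of positive elements with respect to traces \cite{Ror04}.
A finite strongly self-absorbing \cstar-algebra is monotracial and belongs to $\FA$; see \cite{TW07,Win11}.

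\begin{defi}[see \cite{Sza21}]
Let $\alpha:\Gamma\curvearrowright A$ and $\beta:\Gamma\curvearrowright B$ be actions on unital \cstar-algebras.
A \emph{cocycle morphism} $(\phi,w):A\to B$ consists of a unital $*$-homomorphism $\phi$ and unitaries $w_g\in B$ with $w_{gh}=w_g\beta_g(w_h)$ and $\phi\alpha_g=\ad(w_g)\beta_g\phi$.
Composition, and conjugation by a unitary $v\in B$, are given by
\[
(\psi,w')(\phi,w)=(\psi\phi,\psi(w_g)w'_g),\qquad
\ad(v)(\phi,w)=(\ad(v)\phi,vw_g\beta_g(v)^*).
\]
We usually suppress the cocycle from the notation.
Equality, congruence modulo an ideal, convergence and (approximate) unitary equivalence of cocycle morphisms always refer to both components.
An invertible cocycle morphism is a \emph{cocycle conjugacy}, and we write $\alpha\cc\beta$ if one exists.
\end{defi}

\begin{defi}
A \emph{twist} for $\Gamma$ is a central extension $\hN$ of a normal subgroup $N\subseteq\Gamma$ by $\IT$, with quotient map $k\mapsto\dot k$, together with an action of $\Gamma$ on $\hN$ that fixes $\IT$, lifts the conjugation action on $N$, and satisfies $\dot k\cdot l=klk^{-1}$.
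A \emph{$(\Gamma,\hN)$-algebra} is a \cstar-algebra $C$ with an action $\gamma:\Gamma\curvearrowright C$ and a homomorphism $k\mapsto u^C_k$ from $\hN$ to the unitary multipliers of $C$ such that
\[
u^C_z=z\eins\ \ (z\in\IT),\qquad \gamma_{\dot k}=\ad(u^C_k),\qquad\gamma_g(u^C_k)=u^C_{g\cdot k}.
\]
A cocycle morphism $(\phi,w):A\to B$ between unital $(\Gamma,\hN)$-algebras \emph{respects $\hN$} if $\phi(u^A_k)=w_{\dot k}u^B_k$ for all $k$.
We then simply call it a \emph{morphism}.
Morphisms are closed under composition, unitary conjugation and pointwise limits.
\end{defi}

\begin{rem}\label{rem:twist}
Let $\alpha$ be an action on a unital \cstar-algebra $A$ with trivial centre.
Its twist $\hN(\alpha)$ is the group of pairs $(h,u)$ with $h\in\Gamma$, $u\in A$ unitary and $\alpha_h=\ad(u)$, where $g\cdot(h,u)=(ghg^{-1},\alpha_g(u))$.
Isomorphisms of twists are understood to be equivariant and to induce the identity on $\IT$ and on $N$.
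The isomorphism class of $\hN(\alpha)$ thus consists of the inner part and Jones' characteristic invariant.
A cocycle conjugacy $(\phi,w)$ from $\alpha$ to $\beta$ induces the isomorphism $(h,u)\mapsto(h,w_h^*\phi(u))$ of twists, and it respects the resulting identification.
\end{rem}

\begin{defi}\label{def:adm}
Let $\alpha$ be an action on $A\in\FA$ with inner part $N$.
For finitely supported functions $\zeta,\zeta':\Gamma/N\to A$ put
\[
\langle\zeta,\zeta'\rangle=\sum_t\zeta(t)^*\zeta'(t),\quad
\|\zeta\|=\|\langle\zeta,\zeta\rangle\|^{1/2},\quad
(g\zeta)(t)=\alpha_g(\zeta(g^{-1}t)).
\]
We call $\alpha$ \emph{amenable modulo inner automorphisms} if there are such functions $\zeta_n$ with
\begin{equation}\label{eq:qap}
\langle\zeta_n,\zeta_n\rangle=\eins,\qquad\|a\zeta_n-\zeta_na\|\to0,\qquad\|g\zeta_n-\zeta_n\|\to0
\end{equation}
for all $a\in A$ and $g\in\Gamma$.
A $(\Gamma,\hN)$-algebra is \emph{admissible} if it belongs to $\FA$, every $g\notin N$ acts by an outer automorphism, and the action is amenable modulo inner automorphisms.
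\end{defi}

If $\Gamma/N$ is amenable, then F\o lner sets give scalar-valued $\zeta_n$.
If $N=\{1\}$, then \eqref{eq:qap} is the quasi-central approximation property, which is equivalent to amenability of the action by \cite{OS21}.

\begin{defi}
For $B\in\FA$ put $\|b\|_2=\sup_{\tau\in T(B)}\tau(b^*b)^{1/2}$ and $B_\infty=\ell^\infty(\IN,B)/c_0(\IN,B)$.
Let $J_B\subseteq B_\infty$ be the ideal of $\|\cdot\|_2$-null sequences, and let $E_B\subseteq B_\infty$ be the \cstar-algebra of $\|\cdot\|_2$-Cauchy sequences.
The uniform tracial completion $\bar B$ is defined by the \emph{trace-kernel extension}
\[
0\longrightarrow J_B\longrightarrow E_B\overset{q}{\longrightarrow}\bar B\longrightarrow0.
\]
We write $\iota_B:B\to E_B$ for the constant embedding, so $j_B=q\iota_B$.
The traces of $B$ and the norm $\|\cdot\|_2$ extend to $\bar B$, and $q$ sends a sequence to its $\|\cdot\|_2$-limit.
Isomorphisms between tracial completions are understood to preserve $\|\cdot\|_2$.
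If $B$ is a $(\Gamma,\hN)$-algebra, then so are all these algebras.
\end{defi}

We frequently use Kirchberg's $\eps$-test \cite[Lemma 3.1]{KR14}, which holds with $\limsup$ in place of ultralimits.
It says that a countable system of conditions on representing sequences has an exact solution, provided that each finite subsystem has arbitrarily good approximate solutions.
For example, approximately unitarily equivalent morphisms from a separable algebra into $B_\infty$ are unitarily equivalent.

\begin{lemma}\label{lem:basic}
Let $\Gamma$ act on $B\in\FA$.
\begin{enumerate}
\item For every separable set $S\subseteq J_B$ there is a $\Gamma$-invariant positive contraction $e\in J_B\cap B'$ with $es=s=se$ for all $s\in S$.
\item Unitaries in $\bar B$ lift to unitaries in $E_B$, and $K_0(J_B)\to K_0(E_B)$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) (Cf.\ \cite[Proposition 1.8]{Sza19}.)
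Enlarge $S$ to a separable invariant \cstar-subalgebra of $J_B$ with $BS\subseteq S$.
By \cite[Lemma 1.4]{Kas88} it has an approximate unit that is asymptotically invariant and asymptotically commutes with $B$.
Now apply the $\eps$-test, with $\|e_n\|_2\to0$ among the conditions.

(ii) Let $(b_n)$ represent a unitary in $M_d(\bar B)$.
By stable rank one we may take each $b_n$ invertible.
Then the unitaries $b_n|b_n|^{-1}$ represent the same element.
Hence the index map $K_1(\bar B)\to K_0(J_B)$ vanishes.
\end{proof}

Every map $r:\IN\to\IN$ with $r(n)\to\infty$ induces an equivariant endomorphism $r^*$ of $B_\infty$ by reindexing.
It preserves $E_B$, and we have $r^*\iota_B=\iota_B$ and $qr^*=q$ on $E_B$.

\begin{theorem}[see {\cite[Section 4]{Sza21}}]\label{thm:intertwining}
Let $\Gamma$ act on separable unital \cstar-algebras $A$ and $B$.
\begin{enumerate}
\item If a cocycle morphism $\phi_\infty:A\to B_\infty$ is unitarily equivalent to $r^*\phi_\infty$ for all $r$ as above, then it is unitarily equivalent to $\iota_B\phi$ for a cocycle morphism $\phi:A\to B$.
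\item If $\phi:A\to B$ and $\psi:B\to A$ are cocycle morphisms and both compositions are approximately unitarily equivalent to the identity, then the actions are cocycle conjugate.
\end{enumerate}
\end{theorem}

\section{Kasparov theory relative to a twist}\label{sec:2}

Fix a twist $\hN$.
In this section $A$ and $C$ are separable $(\Gamma,\hN)$-algebras with actions $\alpha$ and $\gamma$, and $A$ is unital.
Hilbert modules are countably generated.

\begin{defi}
A \emph{representation} $\sigma=(\pi,U)$ of $A$ on a Hilbert $C$-module $X$ consists of a unital $*$-homomorphism $\pi:A\to\CL(X)$ and a linear action $U$ of $\Gamma$ on $X$ such that $\langle U_g\xi,U_g\eta\rangle=\gamma_g\langle\xi,\eta\rangle$, $U_g\pi(a)U_g^{-1}=\pi(\alpha_g(a))$, and
\begin{equation}\label{eq:twist}
U_{\dot k}\,\xi=\pi(u^A_k)\,\xi\,(u^C_k)^*\qquad(k\in\hN,\ \xi\in X).
\end{equation}
A \emph{cycle} $(\sigma_0,\sigma_1,F)$ consists of representations on modules $X_0,X_1$ and an operator $F\in\CL(X_0,X_1)$ which, modulo compact operators, is unitary, $A$-linear and $\Gamma$-invariant.
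It is \emph{degenerate} if these conditions hold exactly, that is, if it is isomorphic to some $(\kappa,\kappa,\eins)$.
A \emph{homotopy} is a cycle over $\CC([0,1],C)$, and an \emph{operator homotopy} is a norm-continuous deformation of $F$ alone.
We write $\KKt(A,C)$ for the set of homotopy classes of cycles.
For non-separable coefficients we take the inductive limit over the separable $(\Gamma,\hN)$-subalgebras.
\end{defi}

For $N=\{1\}$ this is $KK^\Gamma(A,C)$.
Condition \eqref{eq:twist} is modelled on the twisted theory of Chabert--Echterhoff \cite{CE01}; see \cite{AKK24} for a far more general framework.
If $x$ is the class of $(\sigma_0,\sigma_1,F)$, then $x_*[\eins_A]\in K_0(C)$ is the index of $F$.

\begin{prop}\label{prop:KK}
The sets $\KKt(A,C)$ are abelian groups and carry an associative Kasparov product.
Two cycles have the same class if and only if they become operator homotopic, up to isomorphism, after adding degenerate cycles.
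\end{prop}
\begin{proof}
For $N=\{1\}$ see \cite[Section 2]{Kas88}, \cite{Ska84} and \cite[Section 5]{BS89}.
These proofs stay within the class of modules satisfying \eqref{eq:twist}, for the following reason.
The condition does not involve $F$, and it passes to direct sums, invariant submodules and interior tensor products.
The product of two cycles is a cycle on the tensor product of their modules.
Its uniqueness, its associativity, and its compatibility with degenerate cycles and operator homotopies are all obtained from operator homotopies on such tensor products.

For the last assertion one uses Kasparov's lemma that the two endpoint evaluations $\CC[0,1]\to\IC$ are operator homotopic after adding degenerate cycles.
One tensors this relation with $C$ and takes the product with the given homotopy.
The only new modules that enter are of the form $C\otimes H$ for a Hilbert space $H$ with trivial action, and these satisfy \eqref{eq:twist}, read with multipliers if $C$ is not unital.
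\end{proof}

\begin{nota}\label{nota:pairs}
Two representations $\sigma=(\pi,U)$ and $\sigma'=(\pi',U')$ on the same module form a \emph{Cuntz pair} if all $\pi(a)-\pi'(a)$ and $U'_gU_g^{-1}-\eins$ are compact.
We write $[\sigma,\sigma']$ for the class of $(\sigma,\sigma',\eins)$.

A morphism $(\phi,w):A\to C$ is the same as a representation on the module $C$, via $U_g(c)=w_g\gamma_g(c)$.
We write $[\phi]$ for the class of $(\phi,0,0)$.
If morphisms $\phi,\psi$ agree modulo an invariant ideal $I$, then they restrict to a Cuntz pair on the module $I$, with class $[\phi,\psi]\in\KKt(A,I)$.
The usual rules hold, with the usual proofs.
The class is natural in $(C,I)$, its image in $\KKt(A,C)$ is $[\phi]-[\psi]$, and
\[
[\phi,\psi]+[\psi,\psi']=[\phi,\psi'],\qquad[\phi\chi,\psi\chi]=[\chi]\otimes[\phi,\psi].
\]

For an invariant ideal $I\subseteq C$ we write $\check X=X/XI$, and $\check\sigma$, $\check T$ for the induced representations and operators.
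An operator $T:X_0\to X_1$ is \emph{$I$-compact} if it is compact and $\check T=0$.
Equivalently, it lies in the closed span of the operators $|\xi\rangle\langle\eta|$ with $\xi\in X_1I$ and $\eta\in X_0I$.
Restriction identifies the $I$-compact operators on $X$ isometrically with $\CK(XI)$.

Finally, the \emph{defects} of $T\in\CL(X)$ with respect to $\sigma=(\pi,U)$ are the operators $[T,\pi(a)]$ and $U_gTU_g^{-1}-T$.
Let $\FD(\sigma)$ be the \cstar-algebra of operators whose defects are all compact.
\end{nota}

The next three lemmas are versions of known facts.
The first is the stable uniqueness theorem of Lin and Dadarlat--Eilers, whose equivariant form is due to Gabe--Szab\'o \cite{GS25}.

\begin{lemma}\label{lem:stable}
If $[\sigma,\sigma']=0$, then there are a representation $\kappa$ and unitaries $v_n\in\eins+\CK$ such that $v_n(\sigma\oplus\kappa)v_n^*\to\sigma'\oplus\kappa$ in norm, at each $a\in A$ and $g\in\Gamma$.
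\end{lemma}
\begin{proof}
For some $\kappa$, the cycle $(\sigma\oplus\kappa,\sigma'\oplus\kappa,\eins)$ is operator homotopic to one whose operator $W$ is an exact unitary intertwiner.
Thus $W$ is connected to $\eins$ in the unitary group of $\FD(\sigma\oplus\kappa)/\CK$.
So $W$ is a compact perturbation of a finite product $\prod_j\exp(iT_j)$ with $T_j\in\FD(\sigma\oplus\kappa)$ self-adjoint.
By \cite[Lemma 1.4]{Kas88} there is an approximate unit $(e_n)$ of $\CK$ whose defects tend to zero.
Then the defects of $y_n=\prod_j\exp\big(i(\eins-e_n)T_j(\eins-e_n)\big)$ tend to zero as well, and $v_n=Wy_n^*$ is as required.
\end{proof}

\begin{lemma}\label{lem:dual}
For every representation $\sigma$ on $X$ and every invariant ideal $I\subseteq C$, the map $\FD(\sigma)\to\FD(\check\sigma)$ is surjective.
\end{lemma}
\begin{proof}
The map $\CK(X)\to\CK(\check X)$ is onto, and hence so is $\CL(X)\to\CL(\check X)$ by the noncommutative Tietze theorem.
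Let $T\in\CL(X)$ satisfy $\check T\in\FD(\check\sigma)$.
Let $\partial_1,\partial_2,\dots$ enumerate the defect maps given by $\Gamma$ and by a dense sequence in $A$.
Write $\partial_jT=K_j+L_j$ with $K_j$ compact and $\check L_j=0$.

By \cite[Lemma 1.4]{Kas88} we can choose an approximate unit $0=e_0\le e_1\le\dots$ of $\CK(X)$ such that $d_n=(e_n-e_{n-1})^{1/2}$ satisfies
\[
\sum_n\big(\|\partial_jd_n\|+\|K_jd_n\|+\|[T,d_n]\|\big)<\infty\quad\text{for all }j.
\]
Each $L_jd_n$ is $I$-compact.
The same lemma therefore gives $I$-compact positive contractions $f_n$ with $\|\partial_jf_n\|+\|(\eins-f_n)L_jd_n\|\le2^{-n}$ for $j\le n$.
Consider the strictly convergent sum $T'=\sum_nd_n(\eins-f_n)Td_n$.
Applying $\partial_j$ termwise gives a norm-summable series of compact operators, so $T'\in\FD(\sigma)$.
Moreover $\check T'-\check T=\sum_n\check d_n[\check T,\check d_n]$ is compact, so a compact perturbation of $T'$ lifts $\check T$.
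\end{proof}

\begin{lemma}\label{lem:index}
Let $I\subseteq C$ be an invariant ideal.
Suppose that $S\in\CL(X_0,X_1)$ is unitary modulo $I$-compact operators, and that its restriction $X_0I\to X_1I$ has index $0\in K_0(I)$.
Then there is a representation of $A$ on a Hilbert $I$-module $Y$ such that $S\oplus\eins_Y$ is an $I$-compact perturbation of a unitary.
\end{lemma}
\begin{proof}
Represent $A$ unitally on $\ell^2$, and let $N$ act on $\ell^2\otimes I$ by \eqref{eq:twist}.
Inducing from $N$ to $\Gamma$ gives a representation on a module $Y$ that contains $\ell^2\otimes I$ as a summand.
By the stabilization theorem, $Y$ and $X_iI\oplus Y$ are isomorphic to $\ell^2\otimes I$.
So $S\oplus\eins_Y$ defines a unitary with trivial $K_1$-class in the corona algebra of $I\otimes\CK$.
After we replace $Y$ by a finite multiple, this unitary is homotopic to $\eins$ and hence lifts.
Thus an $I$-compact perturbation $S'$ of $S\oplus\eins_Y$ restricts to a unitary $X_0I\oplus Y\to X_1I\oplus Y$.
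The $I$-compact operators $S'^*S'-\eins$ and $S'S'^*-\eins$ vanish on these submodules, so they are zero.
\end{proof}

\section{Lifts along the trace-kernel extension}\label{sec:3}

In this section $A$ and $B$ are admissible $(\Gamma,\hN)$-algebras with actions $\alpha$ and $\beta$.
We write $J=J_B$ and $E=E_B$, and we denote all actions induced by $\beta$ by the same letter.
We first show that representations over $\bar B$ can be lifted if one does not prescribe the module.
The convexity argument in Step 1 is standard for tracially complete algebras; cf.\ \cite{CCEGSTW}.

\begin{lemma}\label{lem:section}
Let $B\subseteq C\subseteq\bar B$ be a separable invariant \cstar-subalgebra.
There is an equivariant u.c.p.\ map $s:C\to E$ with $qs=\id_C$ and $s|_B=\iota_B$.
If $E_0\subseteq E$ is a separable invariant \cstar-subalgebra with $s(C)\subseteq E_0$ and $q(E_0)=C$, then every representation of $A$ over $C$ is isomorphic to the reduction modulo $E_0\cap J$ of a representation over $E_0$.
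\end{lemma}
\begin{proof}
\textbf{Step 1:} There is a u.c.p.\ map $s_0:C\to E$ with $qs_0=\id_C$.
Fix a finite set $F\subset C$.
For a u.c.p.\ map $\chi:C\to B$ and $\tau\in T(B)$ put
\[
f(\chi,\tau)=\sum_{c\in F}\tau(|\chi(c)-c|^2).
\]
This is convex in $\chi$, and continuous and affine in $\tau$.
For fixed $\tau$, the algebra $\pi_\tau(B)''$ is hyperfinite by Connes' theorem \cite{Con76}.
So the image of $F$ in it is almost fixed, in the $2$-norm of $\tau$, by the expectation onto a finite-dimensional subalgebra.
By the Kaplansky and Choi--Effros theorems, the inclusion of that subalgebra is approximated in this $2$-norm by u.c.p.\ maps into $B$.
Hence $\inf_\chi f(\chi,\tau)=0$, and the minimax theorem gives $\inf_\chi\max_\tau f(\chi,\tau)=0$.
Letting $F$ increase, we obtain a sequence of maps that represents $s_0$.

\textbf{Step 2:} There is an equivariant u.c.p.\ map $s_1:C\to B_\infty$ with $s_1|_B=\iota_B$.
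Nuclearity of $B$ and Arveson's theorem give a sequence of u.c.p.\ maps $C\to B$ that defines an extension $\chi:C\to B_\infty$ of $\iota_B$.
It is a $B$-bimodule map, so it is $N$-equivariant.
For $\zeta:\Gamma/N\to B$ with $\langle\zeta,\zeta\rangle=\eins$ consider the u.c.p.\ map
\[
\chi_\zeta(c)=\sum_{gN}\zeta(gN)^*\,\beta_g\chi\beta_g^{-1}(c)\,\zeta(gN).
\]
Then $\beta_g\chi_\zeta\beta_g^{-1}=\chi_{g\zeta}$, $\|\chi_\zeta-\chi_{\zeta'}\|\le2\|\zeta-\zeta'\|$, and $\chi_\zeta(b)=\langle\zeta,b\zeta\rangle$ for $b\in B$.
So \eqref{eq:qap} and the $\eps$-test give $s_1$.

\textbf{Step 3:} The elements $\beta_gs_0(c)-s_0\beta_g(c)$ and $s_0(b)-b$, for $g\in\Gamma$, $c\in C$ and $b\in B$, form a separable subset of $J$.
Choose $e$ for this set as in Lemma \ref{lem:basic}(i).
Then
\[
s(c)=(\eins-e)^{1/2}s_0(c)(\eins-e)^{1/2}+e^{1/2}s_1(c)e^{1/2}
\]
has the required properties.

Given a representation on a Hilbert $C$-module $Y$, form the Stinespring module $Y\otimes_sE_0$, with inner product $\langle\xi\otimes b,\eta\otimes b'\rangle=b^*s(\langle\xi,\eta\rangle)b'$.
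Let $A$ act on the first factor and $\Gamma$ diagonally.
Condition \eqref{eq:twist} holds because $s$ is a $B$-bimodule map.
The map $\xi\otimes b\mapsto\xi q(b)$ identifies the reduction with $Y$.
\end{proof}

\begin{nota}
For the rest of the section fix a morphism $(\theta,w):A\to\bar B$.
A \emph{lift} is a morphism $\phi:A\to E$ with $q\phi=\theta$.
Choose unitaries $\tilde w_g\in E$ with $q(\tilde w_g)=w_g$ and $\tilde w_1=\eins$.
A \emph{stage} is a separable invariant \cstar-subalgebra $E_0\subseteq E$ that contains $B$ and all $\tilde w_g$ and satisfies $\theta(A)\subseteq q(E_0)$.
For a stage $E_0$ put
\[
J_0=E_0\cap J,\qquad P=E_0\cap q^{-1}(\theta(A)),\qquad p=\theta^{-1}q:P\to A,
\]
so that $\ker p=J_0$.
The groups $\KKt(A,E)$ and $\KKt(A,J)$ are the limits of $\KKt(A,E_0)$ and $\KKt(A,J_0)$ over all stages.

Define $\lambda_g(y)=\tilde w_g\beta_g(y)$ for $y\in B_\infty$, and $\beta'_g=\ad(\tilde w_g)\beta_g$.
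Then $\beta'_g(P)=P$, $p\beta'_g=\alpha_gp$ and $\lambda_g(by)=\beta'_g(b)\lambda_g(y)$.
Moreover
\begin{equation}\label{eq:lambda}
\lambda_g\lambda_h(y)=m_{g,h}\lambda_{gh}(y),\qquad\lambda_{\dot k}(y)=\tilde u_k\,y\,(u^B_k)^*,
\end{equation}
where $m_{g,h}=\tilde w_g\beta_g(\tilde w_h)\tilde w_{gh}^*\in\eins+J_0$, and where $\tilde u_k=\tilde w_{\dot k}u^B_k\in P$ satisfies $p(\tilde u_k)=u^A_k$.
\end{nota}

The following is the only place in the proof of Theorem \ref{thmB} where we use that $\alpha_g$ is outer for $g\notin N$.

\begin{prop}\label{prop:embed}
Let $E_0$ be a stage and $(\pi,U)$ a representation of $A$ on a Hilbert $J_0$-module $Y$.
There is a linear map $V:Y\to J$ such that
\[
V(\xi)^*V(\eta)=\langle\xi,\eta\rangle,\qquad bV(\xi)=V(\pi(p(b))\xi),\qquad\lambda_g(V(\xi))=V(U_g\xi)
\]
for all $\xi,\eta\in Y$, $b\in P$ and $g\in\Gamma$.
In particular $J_0V(Y)=0$.
\end{prop}
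\begin{proof}
Fix a pure state $\omega$ on $A$ and a positive contraction $e\in J$ that acts as a unit on $J_0$.

\textbf{Step 1:} We find $r\in B_\infty$ such that
\begin{equation}\label{eq:r}
r^*br=\omega(p(b))e,\qquad r^*b\lambda_g(r)=0\qquad(b\in P,\ g\notin N).
\end{equation}
By the $\eps$-test it suffices to find a contraction that satisfies this up to $\eps>0$ for finitely many $b$ and $g$.

We use two facts.
By excision \cite[Proposition 2.2]{AAP86}, $\|a_0(a-\omega(a))a_0\|$ can be made arbitrarily small for finitely many $a\in A$, with $a_0\in A$ positive of norm one.
By \cite[Lemma 1.1]{Kis81}, if $\alpha_g$ is outer and $a\in A$, then every non-zero hereditary subalgebra of $A$ contains positive elements $a_0$ of norm one with $\|a_0a\alpha_g(a_0)\|$ arbitrarily small.
Up to a factor $4$, either estimate passes from $a_0$ to all positive contractions in the hereditary subalgebra generated by $(a_0-\frac12)_+$.
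We apply the first fact once and then the second finitely many times, shrinking the hereditary subalgebra each time.
This gives positive elements $a_0,a_1\in A$ of norm one such that $a_0a_1=a_1$ and
\[
\|a_0\big(p(b)-\omega(p(b))\big)a_0\|\le\eps,\qquad\|a_0p(b)\alpha_g(a_0)\|\le\eps
\]
for the given $b$ and $g$.

Lift $a_0,a_1$ to positive contractions $b_0,b_1\in P$ and put $f=b_1^{1/2}(\eins-e)b_1^{1/2}$.
Since $J_0b_1^{1/2}\subseteq J_0$ and $(\eins-b_0)b_1^{1/2}\in J_0$, we have $J_0f=0$ and $b_0f=f$.
Represent $f$ and $e$ by positive contractions $f_n,e_n\in B$.
As $q(f)=\theta(a_1)$ and $(a_1-\frac12)_+$ is full in $A$, we have
\[
\liminf_n\inf_{\tau\in T(B)}\tau\big((f_n-\tfrac12)_+\big)>0.
\]
As $\|e_n\|_2\to0$, there are $0<\delta_n\to0$ with $\sup_\tau d_\tau((e_n-\delta_n)_+)\to0$.
For large $n$, strict comparison thus gives $r_n\in B$ such that $r_n^*r_n=(e_n-2\delta_n)_+$ and $r_nr_n^*$ lies in the hereditary subalgebra generated by $(f_n-\frac12)_+$.
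The element $r=(r_n)$ satisfies $r^*r=e$ and $r\in\overline{fB_\infty}$.
Hence $J_0r=0$ and $b_0r=r$.
The first equation implies $\|r^*b'\|\le\|p(b')\|$ for all $b'\in P$.
Therefore both
\[
r^*\big(b-\omega(p(b))\big)r=r^*b_0\big(b-\omega(p(b))\big)b_0r
\quad\text{and}\quad
r^*b\lambda_g(r)=r^*b_0b\beta'_g(b_0)\lambda_g(r)
\]
have norm at most $\eps$.

\textbf{Step 2:} We find $V_0:Y\to J$ that satisfies the first two identities of the statement, as well as $V_0(Y)^*\lambda_g(V_0(Y))=0$ for $g\notin N$.
Let $(\pi_\omega,H_\omega,\Omega)$ be the GNS triple of $\omega$.
By \eqref{eq:r}, the formula
\[
R\big(\pi_\omega(p(b))\Omega\otimes c\big)=brc\qquad(b\in P,\ c\in J_0)
\]
defines a map $R:H_\omega\otimes J_0\to J$ that has these three properties, with $\pi_\omega\otimes\eins$ in place of $\pi$.
The algebra $A$ is nuclear, and $\pi_\omega$ is faithful with no non-zero compact operator in its range.
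So by Kasparov's version of Voiculescu's theorem \cite[Theorem 6]{Kas80}, there are isometries $S_n\in\CL(Y,H_\omega\otimes J_0)$ with $\|S_n\pi(a)-(\pi_\omega(a)\otimes\eins)S_n\|\to0$ for all $a\in A$.
Applying the $\eps$-test to the values of $RS_n$ on a countable dense set gives $V_0:Y\to B_\infty$.
The identity $V_0(\xi)^*V_0(\eta)=\langle\xi,\eta\rangle$ forces $V_0$ to be a right $E_0$-module map with range in $J$.

\textbf{Step 3:} The maps $\lambda_gV_0U_g^{-1}$ also satisfy the first two identities.
In particular $J_0$ annihilates their ranges, so the elements $m_{g,h}$ act trivially there.
By \eqref{eq:twist} and \eqref{eq:lambda} we have $\lambda_hV_0=V_0U_h$ for $h\in N$.
It follows that $V_{gN}=\lambda_gV_0U_g^{-1}$ depends only on the coset $gN$.
It also follows that $\lambda_gV_t=V_{gt}U_g$, and that $V_t(Y)^*V_{t'}(Y)=0$ for $t\ne t'$ in $\Gamma/N$.
For finitely supported $\zeta:\Gamma/N\to A$ put $V^\zeta(\xi)=\sum_tV_t(\pi(\zeta(t))\xi)$.
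Then
\begin{gather*}
V^\zeta(\xi)^*V^\zeta(\eta)=\big\langle\xi,\pi(\langle\zeta,\zeta\rangle)\eta\big\rangle,\\
bV^\zeta=V^{p(b)\zeta},\qquad V^\zeta\pi(a)=V^{\zeta a},\qquad\lambda_gV^\zeta=V^{g\zeta}U_g.
\end{gather*}
In particular $\|V^\zeta\|\le\|\zeta\|$.
For $\zeta_n$ as in \eqref{eq:qap}, the maps $V^{\zeta_n}$ thus satisfy all three identities asymptotically.
The $\eps$-test finishes the proof.
\end{proof}

\begin{defi}
Let $E_0$ be a stage and $\kappa=(\pi,U)$ a representation on a Hilbert $E_0$-module $Y$.
On $X=E_0\oplus Y$ put
\[
\Delta(b)=b\oplus\pi(p(b))\quad(b\in P),\qquad W_g=\lambda_g\oplus U_g\quad(g\in\Gamma).
\]
Let $\CK_0\subseteq\CL(X)$ be the ideal of $J_0$-compact operators.
A representation $\sigma=(\pi',U')$ on $X$ is \emph{adapted} to $\kappa$ if $\pi'(p(b))-\Delta(b)\in\CK_0$ and $U'_gW_g^{-1}\in\eins+\CK_0$ for all $b\in P$ and $g\in\Gamma$.
\end{defi}

For example, $\phi\oplus\kappa$ is adapted for every lift $\phi:A\to E_0$.
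The next lemma turns an arbitrary adapted representation into a lift.

\begin{lemma}\label{lem:transfer}
In this situation there are a stage $E_1\supseteq E_0$ and a unital $*$-homomorphism $\rho:\Delta(P)+\CK_0\to E_1$ with the following properties.
For every adapted $\sigma=(\pi',U')$, the pair
\[
\phi_\sigma=\big(\rho\pi',\ \rho(U'_gW_g^{-1})\tilde w_g\big)
\]
is a lift.
Moreover:
\begin{enumerate}
\item $\phi_{\phi\oplus\kappa}=\phi$ for every lift $\phi:A\to E_0$, and $\phi_{v\sigma v^*}=\ad(\rho(v))\phi_\sigma$ for every unitary $v\in\eins+\CK_0$.
\item After extension of coefficients to $E_1$, the representations $\sigma$ and $\phi_\sigma\oplus\kappa$ are joined by a pointwise norm-continuous path of representations that is constant modulo $(E_1\cap J)$-compact operators.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Proposition \ref{prop:embed} to the restriction of $\kappa$ to $YJ_0$.
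Let $E_1\supseteq E_0$ be a stage that contains the range of the resulting map $V$.
Put $J_1=E_1\cap J$ and $X_1=E_1\oplus(Y\otimes_{E_0}E_1)$.
The formulas for $\Delta(b)$ and $W_g$ make sense on $X_1$ as well.
For $t\in[0,\pi/2]$ define
\[
T_t:J_0\oplus YJ_0\to X_1J_1,\qquad T_t(c\oplus\xi)=\big(c+\cos(t)V(\xi)\big)\oplus\big(\sin(t)\,\xi\otimes\eins\big).
\]
Since $J_0V(\xi)=0$, each $T_t$ preserves inner products.
It also commutes with all $\Delta(b)$ and $W_g$.
Hence
\[
\rho_t(\Delta(b))=\Delta(b),\qquad\rho_t(|\xi\rangle\langle\eta|)=|T_t\xi\rangle\langle T_t\eta|\qquad(b\in P,\ \xi,\eta\in XJ_0)
\]
defines a unital $*$-homomorphism $\rho_t:\Delta(P)+\CK_0\to\CL(X_1)$ that commutes with each $\ad(W_g)$.
The two formulas are consistent: if $\Delta(b)\in\CK_0$, then $b\in J_0$ and both give $b\oplus0$.
The maps $\rho_t$ depend continuously on $t$ and send $\CK_0$ to $J_1$-compact operators.

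Let $\sigma$ be adapted and put $z_g=U'_gW_g^{-1}$.
By \eqref{eq:lambda}, the axioms of a representation amount to the following relations in $\Delta(P)+\CK_0$ between $\pi'$ and the unitaries $z_g$:
\begin{gather*}
z_g\ad(W_g)(z_h)\Delta(m_{g,h})=z_{gh},\qquad z_g\ad(W_g)(\pi'(a))z_g^*=\pi'(\alpha_g(a)),\\
z_{\dot k}\Delta(\tilde u_k)=\pi'(u^A_k).
\end{gather*}
These are preserved by $\rho_t$.
So $\sigma_t=(\rho_t\pi',\rho_t(z_g)W_g)$ is a continuous path of representations on $X_1$, constant modulo $J_1$-compact operators.
Its endpoint $\sigma_{\pi/2}$ is $\sigma$ with extended coefficients.

The range of $T_0$ lies in the first summand.
Therefore $\rho_0(\Delta(b)+K)$ has the form $\rho(\Delta(b)+K)\oplus\pi(p(b))$, for a $*$-homomorphism $\rho$ with $\rho\Delta=\id_P$ and $\rho(\CK_0)\subseteq J_1$.
Thus $\sigma_0=\phi_\sigma\oplus\kappa$, and $\phi_\sigma$ is a lift.
This proves (ii).
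Part (i) follows from $\rho\Delta=\id_P$ and $\rho\ad(W_g)=\beta'_g\rho$.
\end{proof}

We can now classify lifts.
For the trivial group compare \cite{CGSTW,Sch24}, and for the strongly outer setting \cite{Gar26}.

\begin{theorem}\label{thm:lifts}
Let $A$ and $B$ be admissible and let $\theta:A\to\bar B$ be a morphism.
\begin{enumerate}
\item If $y\in\KKt(A,E)$ satisfies $q_*y=[\theta]$ and $y_*[\eins]=[\eins]$, then there is a lift $\phi$ with $[\phi]=y$.
\item If $\phi$ is a lift and $z\in\KKt(A,J)$ has trivial image in $\KKt(A,E)$, then there is a lift $\psi$ with $[\psi,\phi]=z$.
\item Lifts $\phi,\psi$ with $[\phi,\psi]=0$ in $\KKt(A,J)$ are unitarily equivalent in $B_\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) Choose a stage $E_0$ over which $y$ is represented by a cycle $(\sigma_0,\sigma_1,F)$ on modules $Y_0,Y_1$, and such that the two hypotheses hold over $C=q(E_0)$ and $E_0$ respectively.
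Without changing $C$, we may assume that $E_0$ contains the range of the map $s$ from Lemma \ref{lem:section}.

By Proposition \ref{prop:KK}, the cycles $(\check\sigma_0,\check\sigma_1,\check F)$ and $(\theta,0,0)$ become operator homotopic after adding degenerate cycles.
Degenerate cycles lift to degenerate cycles by Lemma \ref{lem:section}, so we can absorb the first of them into our representative of $y$.
Then there is an operator homotopy $(G_t)_{t\in[0,1]}$ from $\check F$ to a coisometry $G_1$ that intertwines $\check\sigma_0$ and $\check\sigma_1$ exactly, such that the restriction of $\check\sigma_0$ to $\ker G_1$ is isomorphic to $\theta$.
The unitary path $\check F^*G_t$ in $\FD(\check\sigma_0)/\CK$ starts at $\eins$.
By Lemma \ref{lem:dual} it lifts to such a path in $\FD(\sigma_0)/\CK$.
After an operator homotopy and a compact perturbation we may therefore assume $\check F=G_1$.

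Let $\xi\in Y_0$ lift the vector in $\ker G_1$ that corresponds to $\eins\in C$, and define
\[
S:E_0\oplus Y_1\to Y_0,\qquad S(b\oplus\eta)=\xi b+F^*\eta.
\]
Then $S$ is unitary modulo compact operators, and $\check S$ is a unitary that intertwines $\theta\oplus\check\sigma_1$ with $\check\sigma_0$.
So $S$ is unitary modulo $J_0$-compact operators.
Its index in $K_0(J_0)$ maps to $[\eins]-y_*[\eins]=0$ in $K_0(E_0)$.
By Lemma \ref{lem:basic}(ii), this index vanishes after we extend coefficients to a larger stage.
By Lemma \ref{lem:index}, after adding a degenerate cycle over $J_0$ we find a unitary $S'$ such that $S'-S$ is $J_0$-compact.

Put $\sigma=S'^*\sigma_0S'$, and let $Q:E_0\oplus Y_1\to Y_1$ be the projection.
As $FS'-Q$ is compact, $(\sigma,\sigma_1,Q)$ is a cycle representing $y$.
We claim that $\sigma$ is adapted to $\sigma_1$.
The differences in question are compact, because $(\sigma,\sigma_1,Q)$ is a cycle and $\eins-Q^*Q$ is compact.
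Their reductions vanish, because $\check\sigma=\theta\oplus\check\sigma_1$.
By Lemma \ref{lem:transfer}(ii), $y$ is therefore the class of $(\phi_\sigma\oplus\sigma_1,\sigma_1,Q)$, which is $[\phi_\sigma]$.

(ii) By Lemma \ref{lem:basic}(ii) we have $z_*[\eins]=0$.
So at some stage, which we may take to contain the range and the cocycle of $\phi$, the class $z$ is represented by a cycle of index zero over $J_0$.
By Lemma \ref{lem:index} we may take its operator to be unitary.
Thus $z=[\sigma_0,\sigma_1]$ for a Cuntz pair on a Hilbert $J_0$-module, which we regard as an $E_0$-module.
The representation $\sigma=\phi\oplus\sigma_0$ is adapted to $\sigma_1$.
For $\psi=\phi_\sigma$, Lemma \ref{lem:transfer}(ii) gives
\[
[\psi,\phi]=[\psi\oplus\sigma_1,\phi\oplus\sigma_1]=[\phi\oplus\sigma_0,\phi\oplus\sigma_1]=z\quad\text{in }\KKt(A,J).
\]

(iii) Choose a stage with $[\phi,\psi]=0$ in $\KKt(A,J_0)$.
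Lemma \ref{lem:stable} gives a representation $\kappa$ on a Hilbert $J_0$-module $Y$ and unitaries $v_n\in\eins+\CK_0$ such that $v_n(\phi\oplus\kappa)v_n^*\to\psi\oplus\kappa$ on $J_0\oplus Y$.
Regarded on $E_0\oplus Y$, all these representations are adapted to $\kappa$.
Their differences thus lie in $\CK_0$, so the convergence holds there too.
By Lemma \ref{lem:transfer}(i) we obtain $\ad(\rho(v_n))\phi\to\psi$.
The $\eps$-test gives exact unitary equivalence.
\end{proof}

\section{The classification theorems}\label{sec:4}

\begin{lemma}\label{lem:formula}
Let $A,B,B'$ be admissible.
Let $\chi:A\to E_B$ be a morphism with $[\chi]=x\otimes[\iota_B]$ for some $x\in\KKt(A,B)$.
If $\Psi,\Psi':E_B\to E_{B'}$ are morphisms with $q\Psi=q\Psi'$, then
\[
[\Psi\chi,\Psi'\chi]=x\otimes[\Psi\iota_B,\Psi'\iota_B]\quad\text{in }\KKt(A,J_{B'}).
\]
\end{lemma}
\begin{proof}
Choose a separable invariant subalgebra $B\subseteq E_0\subseteq E_B$ over which $\chi$ is defined and $[\chi]=x\otimes[\iota_B]$ holds.
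Both sides equal $x\otimes[\iota_B]\otimes[\Psi|_{E_0},\Psi'|_{E_0}]$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $A,B$ be admissible and let $\theta:\bar A\to\bar B$ be a cocycle conjugacy that respects $\hN$.
Let $\phi_\infty:A\to E_B$ be a lift of $\theta j_A$ with $[\phi_\infty]=x\otimes[\iota_B]$ for some $x\in\KKt(A,B)$.
Then there are a morphism $\phi:A\to B$ and unitaries $v_n\in B$ such that the morphisms $\phi_n=\ad(v_n)\phi$ represent $\phi_\infty$.
Together with the cocycle of $\phi_\infty$, the formula $\Phi((a_n)_n)=(\phi_n(a_n))_n$ defines a morphism $\Phi:E_A\to E_B$ with
\[
\Phi\iota_A=\phi_\infty,\qquad q\Phi=\theta q.
\]
\end{lemma}
\begin{proof}
For every reindexing map $r$, the morphism $r^*\phi_\infty$ is another lift of $\theta j_A$.
Lemma \ref{lem:formula} gives $[\phi_\infty,r^*\phi_\infty]=x\otimes[\iota_B,\iota_B]=0$.
So Theorems \ref{thm:lifts}(iii) and \ref{thm:intertwining}(i) yield $\phi$ and $v_n$.
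The cocycle morphism $\phi$ respects $\hN$ because $\phi_\infty$ does.

The $\phi_n$ are $\|\cdot\|_2$-contractive and converge to $\theta$ on $A$ in $\|\cdot\|_2$.
If a bounded sequence $(a_n)$ in $A$ converges to $a\in\bar A$, it follows that $\limsup_n\|\phi_n(a_n)-\theta(a)\|_2\le2\|a-a'\|_2$ for all $a'\in A$.
Hence $\phi_n(a_n)\to\theta(a)$, which proves the claims about $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
A cocycle conjugacy identifies the twists by Remark \ref{rem:twist}.
Its class $x$ and its extension $\theta$ then have the stated properties.

Conversely, let $\hN$, $x$ and $\theta$ be given.
Then $A$ and $B$ are admissible.
Applying $\theta^{-1}$ to the compatibility condition gives $x^{-1}\otimes[j_A]=[\theta^{-1}j_B]$, so the hypotheses are symmetric.
We call a lift $\phi_\infty:A\to E_B$ of $\theta j_A$ \emph{good} if its class is $x\otimes[\iota_B]$.
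Likewise, a lift $\psi_\infty:B\to E_A$ of $\theta^{-1}j_B$ is good if its class is $x^{-1}\otimes[\iota_A]$.
Good lifts exist in both directions by Theorem \ref{thm:lifts}(i).
Lemma \ref{lem:descent} associates morphisms $\phi,\Phi$ and $\psi,\Psi$ to them.

Fix a good lift $\phi_\infty$.
We claim that there is a good lift $\psi'_\infty$ such that $\psi'\phi$ is approximately unitarily equivalent to $\id_A$.
Start with any good lift $\psi_\infty$.
Both $\iota_A$ and $\Psi\phi_\infty$ are lifts of $j_A$, so we may put
\[
z=[\iota_A,\Psi\phi_\infty]\in\KKt(A,J_A).
\]
Since $[\Psi\phi_\infty]=x\otimes[\Psi\iota_B]=x\otimes[\psi_\infty]=[\iota_A]$, the image of $z$ in $\KKt(A,E_A)$ vanishes.
By Theorem \ref{thm:lifts}(ii) there is a lift $\psi'_\infty$ of $\theta^{-1}j_B$ with $[\psi'_\infty,\psi_\infty]=x^{-1}\otimes z$, and this lift is again good.
Let $\psi'$ and $\Psi'$ be associated to it.
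Then $q\Psi'=\theta^{-1}q=q\Psi$, and Lemma \ref{lem:formula} gives
\[
[\Psi'\phi_\infty,\Psi\phi_\infty]=x\otimes[\psi'_\infty,\psi_\infty]=z.
\]
Hence $[\iota_A,\Psi'\phi_\infty]=0$.
By Theorem \ref{thm:lifts}(iii), $\iota_A$ is unitarily equivalent to $\Psi'\phi_\infty=(\psi'_n\phi_n)_n$.
Each $\psi'_n\phi_n$ is unitarily equivalent to $\psi'\phi$, so the claim follows.

Now exchange the roles of $A$ and $B$ and apply the claim to $\psi'_\infty$.
We obtain $\phi':A\to B$ such that $\phi'\psi'$ is approximately unitarily equivalent to $\id_B$.
Both $\phi$ and $\phi'$ are approximately unitarily equivalent to $\phi'\psi'\phi$, and hence to each other.
Thus Theorem \ref{thm:intertwining}(ii) applies to $\phi$ and $\psi'$.
\end{proof}

\begin{rem}
Let $G$ be a countable amenable group, written as a quotient of a free group $\Gamma$.
An injective homomorphism $G\to\operatorname{Out}(A)$ lifts to an action of $\Gamma$ that is amenable modulo inner automorphisms.
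Two such homomorphisms are conjugate precisely when their lifts are cocycle conjugate, because a cocycle on $\Gamma$ can be prescribed freely on the generators.
So Theorem \ref{thmB} also classifies $G$-kernels on the algebras in $\FA$.
\end{rem}

From now on $\Gamma$ is torsion-free and amenable, and we only use the ordinary theory $KK^\Gamma$.
We rely on the following results.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}
\item \textup{(\cite{Ocn85}; see also \cite{Mas13}.)}
Two $\Gamma$-actions on $\CR$ are cocycle conjugate if and only if their twists are isomorphic.
\item \textup{(\cite{HK01}, \cite[Theorem 8.5]{MN06}.)}
A $KK^\Gamma$-class between separable $\Gamma$-algebras is invertible if its underlying $KK$-class is.
\item \textup{(\cite{HK01} and Atiyah's $L^2$-index theorem; see \cite[Section 6.3]{Val02}.)}
The canonical trace and the trivial character induce the same map $K_0(\mathrm C^*(\Gamma))\to\IZ$.
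\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:trace}
Let $C$ be a separable $\Gamma$-algebra that satisfies the UCT.
Then $C\rtimes\Gamma$ satisfies the UCT.
Moreover, for every action of $\Gamma$ on $\CR$ the map
\[
t_C:KK^\Gamma(C,\CR)\to\operatorname{Hom}(K_0(C\rtimes\Gamma),\IR),\qquad t_C(y)=\hat\tau_\CR\circ(y\rtimes\Gamma)_*,
\]
is bijective.
\end{lemma}
\begin{proof}
Let $\FL$ be the localizing subcategory of $KK^\Gamma$ generated by $\CC_0(\Gamma)$, in the sense of \cite{MN06}.
Its objects satisfy the UCT, and so do their crossed products.
Evaluation at the projection $\delta_1\in\CC_0(\Gamma)$ identifies $KK^\Gamma_*(\CC_0(\Gamma),-)$ with $K_*(-)$.
Hence Brown representability \cite[Section 6]{MN06} gives $C'\in\FL$ and a class in $KK^\Gamma(C',C)$ that is an isomorphism on $K$-theory.
By the UCT and Theorem \ref{thm:known}(ii) this class is invertible.
So $C\in\FL$, which proves the first claim.

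The maps $t_C$ form a natural transformation between cohomological functors that take countable direct sums to products.
Here we use that $\IR$ is divisible, and that the separable invariant subalgebras of $\CR$ are countably directed.
It thus suffices to treat $\CC_0(\Gamma)$ and its suspension.
We have $\CC_0(\Gamma)\rtimes\Gamma\cong\CK(\ell^2\Gamma)$, and $\delta_1$ is a minimal projection.
So the two maps in question are the trace $K_0(\CR)\to\IR$ and the map $K_1(\CR)\to0$.
Both are bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
A trace-preserving cocycle morphism $(\phi,w)$ induces the homomorphism $a\,\mathsf u_g\mapsto\phi(a)w_g\mathsf u_g$ of crossed products, where $\mathsf u_g$ are the canonical unitaries.
This homomorphism represents $[\phi]\rtimes\Gamma$ and preserves the traces $\hat\tau$.
Hence the conditions are necessary.

Conversely, (i) and Theorem \ref{thm:known}(i) give a cocycle conjugacy $\theta:\bar A\to\bar B$.
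By the previous paragraph and by (ii), we have $t_A([\theta j_A])=\hat\tau_A=t_A(x\otimes[j_B])$.
So $[\theta j_A]=x\otimes[j_B]$ by Lemma \ref{lem:trace}, and Theorem \ref{thmB} applies.
\end{proof}

\section{Outer actions on strongly self-absorbing \cstar-algebras}\label{sec:5}

Let $\CD$ be a finite strongly self-absorbing \cstar-algebra, not assumed to satisfy the UCT.
The two factor embeddings $\CD\to\CD\otimes\CD$ are $KK$-equivalences by \cite{DW09}, and hence so is $\id\otimes\eins:A\to A\otimes\CD$ whenever $A$ is $\CD$-stable.
By Theorem \ref{thm:known}(ii), these maps are $KK^\Gamma$-equivalences for all tensor product actions.
Applying Theorem \ref{thmC} to $x=[\id\otimes\eins]$ gives the following version of the absorption theorem \cite[Theorem D]{Sza19} for outer actions.

\begin{cor}
Let $A\in\FA$ be monotracial and $\CD$-stable, and suppose that it satisfies the UCT.
Let $\alpha:\Gamma\curvearrowright A$ be an outer action and $\gamma:\Gamma\curvearrowright\CD$ any action.
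Then $\alpha\cc\alpha\otimes\gamma$ if and only if $\bar\alpha\cc\bar\alpha\otimes\bar\gamma$.
\end{cor}

For the trivial action $\gamma$ we need this without the UCT.

\begin{prop}\label{prop:absorb}
Let $A\in\FA$ be monotracial and $\CD$-stable.
Then $\alpha\cc\alpha\otimes\id_\CD$ for every outer action $\alpha:\Gamma\curvearrowright A$.
\end{prop}
\begin{proof}
Equip $B=A\otimes\CD$ with the outer action $\alpha\otimes\id$, and let $\phi=\id\otimes\eins:A\to B$.
We have $\bar B=\bar A\bar\otimes\CR$.
By Theorem \ref{thm:known}(i) there is a cocycle conjugacy $\Xi$ from $\bar\alpha$ to $\bar\alpha\otimes\id_\CR$.
Choose an isomorphism $m:\CR\bar\otimes\CR\to\CR$ and put
\[
\theta=\Xi^{-1}(\id\otimes m)(\Xi\otimes\id)j_B:B\to\bar A.
\]
The endomorphism $m(\,\cdot\otimes\eins)$ of $\CR$ is a pointwise $\|\cdot\|_2$-limit of inner automorphisms, and $\Gamma$ acts trivially on this copy of $\CR$.
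Hence the cocycle morphism $\theta\phi$ is a pointwise $\|\cdot\|_2$-limit of $\ad(v_n)j_A$ for unitaries $v_n\in\bar A$.
By Kaplansky's theorem we may take $v_n\in A$.
With $v=(v_n)\in A_\infty$, the morphism $\chi=\ad(v)\iota_A$ thus takes values in $E_A$ and lifts $\theta\phi$.

By Theorem \ref{thm:lifts}(i), $\theta$ has a lift $\psi:B\to E_A$ with class $[\phi]^{-1}\otimes[\chi]$.
Then $z=[\chi,\psi\phi]$ has trivial image in $KK^\Gamma(A,E_A)$.
Theorem \ref{thm:lifts}(ii) gives a lift $\psi'$ with $[\psi',\psi]=[\phi]^{-1}\otimes z$, and hence $[\chi,\psi'\phi]=0$.
By Theorem \ref{thm:lifts}(iii), a unitary conjugate $\psi'':B\to A_\infty$ of $\psi'$ satisfies $\psi''\phi=\iota_A$.
In particular its cocycle is trivial.
So $\psi''$ embeds $\eins\otimes\CD$ unitally into the fixed point algebra of $A_\infty\cap A'$.
By the equivariant McDuff theorem \cite[Corollary 3.8]{Sza18}, this implies $\alpha\cc\alpha\otimes\id_\CD$.
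\end{proof}

\begin{theorem}\label{thm:inj}
Let $\alpha,\beta:\Gamma\curvearrowright\CD$ be outer actions.
If $\bar\alpha\cc\bar\beta$, then $\alpha\cc\beta$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:absorb} it suffices to compare $A=(\CD\otimes\CD,\alpha\otimes\id)$ with $B=(\CD\otimes\CD,\beta\otimes\id)$.
The second factor embeddings $i_A:(\CD,\id)\to A$ and $i_B:(\CD,\id)\to B$ are unital $KK^\Gamma$-equivalences.
Put $x=[i_A]^{-1}\otimes[i_B]$.
Let $(\theta_0,w)$ be a cocycle conjugacy from $\bar\alpha$ to $\bar\beta$, and put $\theta=(\theta_0\otimes\id_\CR,w\otimes\eins):\bar A\to\bar B$.
By Theorem \ref{thmB} it remains to show that $[\theta j_Ai_A]=[j_Bi_B]$.

The cocycle $w$ and the trivial cocycle define cocycle morphisms $\IC\to(\CR,\bar\beta)$, with classes $y_w$ and $y_1$.
Both $t_\IC(y_w)$ and $t_\IC(y_1)$ are given by the canonical trace of $\mathrm C^*(\Gamma)$.
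By Lemma \ref{lem:trace} we have $y_w=y_1$ in $KK^\Gamma(\IC,C)$ for some separable invariant subalgebra $C\subset\CR$.
The classes $[\theta j_Ai_A]$ and $[j_Bi_B]$ are obtained from $y_w$ and $y_1$ by tensoring with $\id_\CD$ and applying the inclusion $C\otimes\CD\to\bar B$.
So they agree.
\end{proof}

It remains to realize all twists.
We use the following case of the existence theorem in \cite[Theorem B and Section 3]{CGSTW}.

\begin{theorem}\label{thm:Zembed}
Let $C$ be a unital, separable, nuclear \cstar-algebra that satisfies the UCT.
Let $\tau$ be a faithful tracial state on $C$ that takes integer values on $K_0(C)$.
Then there is a unital trace-preserving embedding $(C,\tau)\to\CZ$.
\end{theorem}

\begin{lemma}\label{lem:models}
\leavevmode
\begin{enumerate}
\item Let $T$ be a unital, separable, nuclear $\Gamma$-algebra with a faithful invariant tracial state, and suppose that $\IC\to T$ is a $KK$-equivalence.
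Then $T$ has a unital, equivariant, trace-preserving embedding into $\CZ$, equipped with some strongly outer action.
\item There is an action $\delta:\Gamma\curvearrowright\CZ$ such that every $g\ne1$ acts non-trivially on $\CZ_\infty\cap\CZ'$, while $\bar\delta$ is implemented by a unitary representation of $\Gamma$ in $\CR$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By Theorem \ref{thm:known}(ii), the inclusion $\mathrm C^*(\Gamma)\to T\rtimes\Gamma$ is a $KK$-equivalence.
By Theorem \ref{thm:known}(iii) and Lemma \ref{lem:trace}, Theorem \ref{thm:Zembed} applies to $T\rtimes\Gamma$ with its canonical trace.
The resulting embedding $T\to\CZ$ is equivariant for an inner action.
Now tensor this action with the Bernoulli shift on $\CZ^{\otimes\Gamma}$.

(ii) Apply Theorem \ref{thm:Zembed} to $\mathrm C^*(\Gamma)$, with the convex combination of the trivial character and the canonical trace in which the latter has weight $4^{-n}$.
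We get representations $v^{(n)}$ of $\Gamma$ in $\CZ$ with $\|v^{(n)}_g-\eins\|_2^2\le2\cdot4^{-n}$.
Put $\delta_g=\bigotimes_n\ad(v^{(n)}_g)$ on $\CZ^{\otimes\IN}\cong\CZ$.
The products $\bigotimes_nv^{(n)}_g$ converge in $\|\cdot\|_2$ to a representation that implements $\bar\delta$.

If $g\ne1$, then $v_g^{(n)}$ has spectrum $\IT$.
Let $f_\pm$ be bump functions supported near $\pm1$.
By simplicity there is an element $z_n$ of norm one in $f_+(v_g^{(n)})\CZ f_-(v_g^{(n)})$, and $\ad(v^{(n)}_g)(z_n)$ is close to $-z_n$.
Placing $z_n$ in the $n$-th tensor factor gives a central sequence that is moved by $\delta_g$.
\end{proof}

\begin{prop}\label{prop:range}
For every twist $\hN$ there are an action $\gamma:\Gamma\curvearrowright\CZ$ and unitaries $U_k\in\CR$, $k\in\hN$, that make $(\CR,\bar\gamma)$ a $(\Gamma,\hN)$-algebra.
\end{prop}
\begin{proof}
Let $Z$ be a copy of $\CZ$ with a strongly outer $\Gamma$-action.
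Let $Z\rtimes\hN$ be the universal \cstar-algebra generated by $Z$ and a unitary representation $u$ of $\hN$ such that $u_z=z\eins$ for $z\in\IT$ and $u_k$ implements the action of $\dot k$.
This is a twisted crossed product by the amenable group $N$.
It is nuclear, and it is simple and monotracial by \cite{Bed91,Bed93}.
We extend the action of $\Gamma$ by letting $g$ send $u_k$ to $u_{g\cdot k}$.
Then $Z\rtimes\hN$ is a $(\Gamma,\hN)$-algebra.

\textbf{Step 1:} We construct an inductive system.
Put $\eps_n=4^{-n}$, and let $Z_1=\CZ^{\otimes\Gamma}$ with the Bernoulli shift.
Given a copy $Z_n$ of $\CZ$ with a strongly outer action, put
\[
A_n=Z_n\rtimes\hN,\qquad T_n=\{f\in\CC([0,1],A_n)\mid f(0)\in Z_n\}.
\]
Let $\tau_n$ be the trace of $A_n$, and let $\nu_n=\tau_n\circ\ev_1\in T(T_n)$.
The inclusion of $Z_n$ into $T_n$ as constant functions is a homotopy equivalence.
So Lemma \ref{lem:models}(i) gives a copy $Z'$ of $\CZ$ with a strongly outer action, and a unital equivariant embedding $\eta:T_n\to Z'$ that induces the trace
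\[
(1-\eps_n)\nu_n+\eps_n\int_0^1\tau_n\circ\ev_t\,dt.
\]
The restriction $\eta|_{Z_n}$ extends to an equivariant homomorphism $\hat\eta:A_n\to A'=Z'\rtimes\hN$ with $\hat\eta(u_k)=u_k$.
Define a continuous family of unital equivariant homomorphisms $\chi_s:T_n\to A'$, $s\in\IR$, by
\[
\chi_s(f)=\begin{cases}
\eta(f),&s\le0,\\
\eta\big(t\mapsto f((1-2s)t)\big),&0\le s\le\frac12,\\
\hat\eta(f(2s-1)),&\frac12\le s\le1,\\
\hat\eta(f(1)),&s\ge1.
\end{cases}
\]
Let $Z_{n+1}=Z'\otimes\CZ$, with the trivial action on the second factor, so that $A_{n+1}=A'\otimes\CZ$.
By Theorem \ref{thm:Zembed} we can embed $\CC[0,1]$ into this factor so that the trace becomes Lebesgue measure.
Then $\CC([0,1],A')\subset A_{n+1}$.
Define
\[
\phi_n:T_n\to T_{n+1},\qquad\phi_n(f)(t)=\big[\,y\mapsto\chi_{(t-y)/\eps_n}(f)\,\big]\in\CC([0,1],A').
\]
This is a well-defined unital equivariant homomorphism, since $\phi_n(f)(0)=\eta(f)\otimes\eins\in Z_{n+1}$.
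Let $L=\varinjlim(T_n,\phi_n)$, with the limit action $\gamma$.

\textbf{Step 2:} We show that $L\otimes\CZ\cong\CZ$.
If $f\ne0$, then $\phi_n(f)(t)\neq0$ for all $t$, because its value at $y=1$ is $\eta(f)$.
All fibres of $T_{n+1}$ are simple, so $\phi_n(f)$ is full.
Hence $L$ is simple.

Every trace on $T_{n+1}$ is an average of the traces $\tau_{n+1}\circ\ev_t$.
For fixed $t$, the set of $y$ with $0<(t-y)/\eps_n<1$ has measure at most $\eps_n$.
For $s\notin(0,1)$, the trace induced by $\chi_s$ dominates $(1-\eps_n)\nu_n$.
So every $\tau\in T(L)$ satisfies $\tau|_{T_n}\ge(1-\eps_n)^2\nu_n$, and the difference has norm at most $2\eps_n$.
It follows that $L$ has a unique trace $\tau$, and that
\begin{equation}\label{eq:2norm}
\tau(f^*f)\le\nu_n(f^*f)+2\eps_n\|f\|^2\qquad(f\in T_n).
\end{equation}
The algebra $L$ is nuclear and satisfies the UCT, and $\IC\to L$ is an isomorphism on $K$-theory.
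Thus $L\otimes\CZ\cong\CZ$, for instance by Theorem \ref{thmC} for the trivial group.

\textbf{Step 3:} For $k\in\hN$ define $f_n^k\in T_n$ by $f^k_n(t)=tu_k$.
The function $\phi_n(f_n^k)(1)$ takes the value $u_k$ at all $y\le1-\eps_n$.
So \eqref{eq:2norm} gives $\|f^k_n-f^k_{n+1}\|_2^2\le4\eps_n+8\eps_{n+1}$ in $L$.
Hence $f^k_n$ converges in $\|\cdot\|_2$ to a contraction $U_k\in\bar L$.
We claim that
\[
U_z=z\eins,\qquad U_kU_l=U_{kl},\qquad\bar\gamma_g(U_k)=U_{g\cdot k},\qquad U_ka=\gamma_{\dot k}(a)U_k
\]
for $z\in\IT$, $k,l\in\hN$, $g\in\Gamma$ and $a\in T_m$.
Indeed, for $n\geq m$ the elements $f^k_n$ satisfy these relations modulo the kernel of $\ev_1:T_n\to A_n$.
By \eqref{eq:2norm} the errors tend to zero in $\|\cdot\|_2$.
So the action $\gamma\otimes\id$ on $L\otimes\CZ\cong\CZ$ and the unitaries $U_k\otimes\eins$ are as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
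The map is injective by Theorem \ref{thm:inj}.
Let $\mu:\Gamma\curvearrowright\CR$ be an action, with twist $\hN$ and inner part $N$.
Choose $\gamma$ and $U_k$ as in Proposition \ref{prop:range}.
Choose $\delta$ as in Lemma \ref{lem:models}(ii), with implementing representation $v$.
Let $\sigma$ be the shift action of $\Gamma$ on $\CZ^{\otimes\Gamma/N}\cong\CZ$.
Consider
\[
\alpha=\gamma\otimes\delta\otimes\sigma\otimes\id_\CD:\Gamma\curvearrowright\CZ\otimes\CZ\otimes\CZ\otimes\CD\cong\CD.
\]
Because of the factor $\delta$, every $g\ne1$ moves a central sequence, so $\alpha$ is outer.
Because of the factor $\sigma$, the automorphism $\bar\alpha_g$ is outer for $g\notin N$.
The unitaries $U_k\otimes v_{\dot k}\otimes\eins\otimes\eins$ make $(\CR,\bar\alpha)$ a $(\Gamma,\hN)$-algebra.
Hence $\hN(\bar\alpha)\cong\hN$, and $\bar\alpha\cc\mu$ by Theorem \ref{thm:known}(i).
\end{proof}

\begin{cor}
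Aperiodic automorphisms of $\CD$ are classified up to outer conjugacy by the outer period and the obstruction \cite{Con75} of their extensions to $\CR$, and all values of these invariants occur.
This applies in particular to $\CZ$ and to the UHF algebras of infinite type.
\end{cor}

\end{document}
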